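# Closed G₂-manifolds with arbitrary fundamental group and no torsion-free G₂-structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact simply connected 7-manifolds that carry a closed G₂-structure but no torsion-free one. More generally, every finitely presented group is the fundamental group of infinitely many homotopy types of such manifolds. The construction adapts the wall-crossing mechanism behind Tolman's non-Hamiltonian circle action with isolated fixed points.

## 1. Introduction

A G₂-structure on a 7-manifold is a positive 3-form $\varphi$. It is *closed* if $d\varphi=0$, and *torsion-free* if also $d{*}\varphi=0$. Closed structures are to torsion-free ones roughly as symplectic forms are to Kähler metrics. They are the starting point of the known constructions of compact manifolds with holonomy G₂, and of the Laplacian flow.

**Previous results.** Fernández [Fe] found the first compact manifold with a closed G₂-structure and no torsion-free one. It is a nilmanifold, and the nilmanifold examples have $b_1\ge2$ [CF]. Fernández, Fino, Kovalev and Muñoz [FFKM] found an example with $\pi_1=\mathbb Z$, and Martín-Merchán [M1] found a non-formal one with $b_1=1$.

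More recently, Martín-Merchán [M2] constructed nine closed G₂-manifolds with finite fundamental group. They satisfy all known topological conditions for holonomy G₂, and whether they admit such metrics is left undecided. That paper records as open the following analogue of the Thurston–Weinstein problem.

> Is there a compact simply connected manifold with a closed G₂-structure but no torsion-free G₂-structure?

We show that there is. We also prove the G₂ analogue of Gompf's theorem [Go] on the fundamental groups of symplectic manifolds.

**Theorem 1.** *For every finitely presented group $G$ there are compact connected 7-manifolds $M$, of infinitely many homotopy types, such that:*

1. *$\pi_1(M)\cong G$;*
2. *$M$ carries a closed G₂-structure invariant under a non-trivial circle action;*
3. *$M$ is not homotopy equivalent to any compact manifold with a torsion-free G₂-structure.*

The main tool is a cohomological existence criterion. Call a 2-form $\omega$ and a 3-form $\rho$ on a 6-manifold $Y$ a *positive pair* if $dt\wedge\omega+\rho$ is positive on $\mathbb R\times Y$. The pair is *closed* if $d\omega=0$ and $d\rho=0$. We orient $Y$ by $\omega^3$.

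If $\omega$ pulls back to zero on a compact submanifold $L$, it defines a class $[\omega_c]\in H^2(Y,L)=H^2_c(Y\setminus L)$. We then put
$$\langle a,b\rangle=\int_{Y\setminus L}a\wedge b\wedge\omega_c,\qquad a,b\in H^2(Y\setminus L).$$
Cohomology has real coefficients unless stated otherwise.

**Theorem 2.** *Let $(\omega,\rho)$ be a closed positive pair on a compact connected 6-manifold $Y$. Let $L\subset Y$ be a non-empty compact 3-dimensional submanifold on which both forms pull back to zero. Let $e\in H^2(Y\setminus L;\mathbb Z)$ take the value $1$ on a suitably oriented linking sphere $S_j$ of each component $L_j$. Suppose there are numbers $c_j>0$ with*
$$\langle a,e\rangle=\sum_j c_j\,a(S_j)\qquad\text{for all }a\in H^2(Y\setminus L).\tag{$*$}$$
*Let $\pi:M\to Y$ be the circle bundle over $Y\setminus L$ with Euler class $e$, compactified by adding $L$ as fixed set. Then $M$ is a smooth manifold with $\pi_1(M)=\pi_1(Y)$. It carries an invariant closed G₂-structure $\varphi$ with $\iota_\xi\varphi=\pi^*\omega$, where $\xi$ generates the action.*

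**The idea.** Tolman [To], building on McDuff [Mc] and Kotschick [Ko], uses K3 surfaces as reduced spaces of a symplectic circle action. Crossing a wall of fixed points bends the Duistermaat–Heckman function downwards. Because $b^+>1$, the function can be strictly convex between walls. The two effects can cancel, so that the family of reduced spaces closes up.

Condition $(*)$ is this balance in G₂ geometry. For $a=e$ it says that the total convexity $\langle e,e\rangle$ equals the total wall contribution $\sum c_j$. In §5 we achieve the balance with a K3 neck, which already settles the simply connected problem. In §§6–7 we achieve it in twistor spaces of hyperbolic orbifolds. These spaces were used by Fine and Panov [FP] to construct symplectic Calabi–Yau 6-manifolds with arbitrary fundamental group.

For circle reductions of G₂-structures see [AS]. The picture of Gibbons–Hawking fixed loci lying over Lagrangians comes from the theory of D6-branes [AG].

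We will use three standard topological facts.

* **(T1)** If a discrete group acts properly on a simply connected manifold, the fundamental group of the quotient is the group modulo the subgroup generated by the elements with fixed points [Ar].
* **(T2)** A surjection of compact connected polyhedra whose fibres are points or 2-spheres induces an isomorphism on $\pi_1$ [Sm].
* **(T3)** The sequence $H^2(Y)\to H^2(Y\setminus L)\to H_3(L)\to H_3(Y)$ is exact. The middle map is $a\mapsto\sum a(S_j)[L_j]$.

## 2. Positive pairs

Throughout, $(i,j,k)$ in a formula for forms is a cyclic permutation of $(1,2,3)$. A *standard triple* on $\mathbb R^4$ is $\omega_i=w^0\wedge w^i+w^j\wedge w^k$ for some coframe $w^0,\dots,w^3$. A 3-form on $\mathbb R^7$ is *positive* if it lies in the open $GL(7,\mathbb R)$-orbit of
$$\varphi_0=u^{123}-\sum u^i\wedge\omega_i .$$
The following linear algebra is standard; see [Do].

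* **(P1)** Positivity of $(\omega,\rho)$ is an open condition. It is unchanged if either form is multiplied by a non-zero number, or if $\alpha\wedge\omega$ is added to $\rho$ for a 1-form $\alpha$.
* **(P2)** The pair is positive if and only if $\rho=\operatorname{Re}\Omega+\alpha\wedge\omega$, where $\Omega\ne0$ is a $(3,0)$-form for a complex structure *compatible* with $\omega$.
* **(P3)** The pair is positive if and only if $\rho=\operatorname{Re}\Omega$, where $\Omega\neq0$ is a $(3,0)$-form for a complex structure *tamed* by $\omega$.

In (P2) and (P3) the data are unique and depend smoothly on the pair.

Given a coframe $u^1,u^2,u^3,v^1,v^2,v^3$, write
$$[A,B,C,D]=A\,u^{123}+B\sum v^i\wedge u^j\wedge u^k-C\sum u^i\wedge v^j\wedge v^k-D\,v^{123}.$$

**Lemma 3.** *If the cubic $Au^3+3Bu^2v-3Cuv^2-Dv^3$ has three pairwise non-proportional real linear factors, then $\big(\sum u^i\wedge v^i,\,[A,B,C,D]\big)$ is a positive pair.*

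*Proof.* Let $GL(2,\mathbb R)$ act simultaneously on the three pairs $(u^i,v^i)$. The 2-form is rescaled, and the 3-form transforms as the cubic does. All cubics of the stated kind are equivalent to $u^3-3uv^2$. This cubic corresponds to $\operatorname{Re}\prod(u^i+\sqrt{-1}\,v^i)$, so (P2) applies. ∎

## 3. Proof of Theorem 2

We construct a closed invariant 3-form $\chi$ on $M$ that is positive along $L$ and satisfies $\iota_\xi\chi=\pi^*\omega$. We then show that $\chi+K\pi^*\rho$ is positive for large $K$.

### Step 1: the local model

Apply (P2) along $L$, obtaining a compatible $J$. The spheres $S_j$ orient the normal bundle of the Lagrangian $L$. So $L$ is orientable, and hence parallelizable. Choose a coframe $u^i$ on $L$, orthonormal for $\omega(\cdot,J\cdot)$.

Weinstein's theorem identifies a neighbourhood of $L$ with a neighbourhood of $L\times0$ in $L\times\mathbb R^3$, so that
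$$\omega=-d\lambda,\qquad\lambda=\sum y_iu^i,$$
and the $\mathbb R^3$-fibres are tangent to $J(TL)$ along $L$. We choose the orientation of the coframe so that $S_j$ is the oriented boundary of a ball in $\mathbb R^3$. The orientation of $Y$ is then $dy_{123}\wedge u^{123}$.

Along $L$ the forms $u^i+\sqrt{-1}\,dy_i$ have type $(1,0)$. Since $\rho$ pulls back to zero on $L$, at points of $L$ we have
$$\rho\equiv\mu\Big(\sum dy_i\wedge u^j\wedge u^k-dy_{123}\Big)\pmod\omega\tag{1}$$
for a nowhere-zero function $\mu$ on $L$.

Put $r=|y|$ and $V=1/(2r)$. We recall the Gibbons–Hawking description of flat $\mathbb R^4$. The quadratic Hopf map $y:\mathbb R^4\to\mathbb R^3$ is an $\mathbb R/2\pi\mathbb Z$-bundle away from $0$. Its standard connection $\theta_0$ has $d\theta_0=-{*}dV$, which has integral $2\pi$ over the unit sphere. The forms
$$\omega_i=\theta_0\wedge dy_i+V\,dy_j\wedge dy_k$$
are a constant standard triple on $\mathbb R^4$. Contracting with half the Euler field gives primitives
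$$\alpha_i=-y_i\theta_0+V(y_j\,dy_k-y_k\,dy_j),\tag{2}$$
which are smooth on all of $\mathbb R^4$.

Since $H^2(L_j\times S^2;\mathbb Z)=H^2(L_j;\mathbb Z)\oplus\mathbb Z$, our circle bundle is, near $L$, the Hopf bundle twisted by a circle bundle on $L$. Thus $M$ is an $\mathbb R^4$-bundle over $L$ near $L$. This defines its smooth structure, and $\pi$ is smooth. Removing $L$ changes neither $\pi_1(M)$ nor $\pi_1(Y)$, and the orbits are contractible in $M$. Hence $\pi_1(M)=\pi_1(Y)$.

Choose a connection $\theta$ over $Y\setminus L$ that near $L$ equals $\theta_0+\mathcal A$, where $\mathcal A$ is a connection on the bundle over $L$. Its curvature $F=d\theta$ represents $2\pi e$. Replace $\theta_0$ by $\theta$ in (2). The resulting forms $\alpha_i$ are smooth near $L$ in $M$, and
$$\sum u^i\wedge\alpha_i=\theta\wedge\lambda+\eta,\qquad \eta=V\sum u^i\wedge(y_j\,dy_k-y_k\,dy_j).$$

Let $c$ be the positive constant $2\pi c_j/\mathrm{vol}(L_j)$ near $L_j$, and put
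$$\chi_0=c\,u^{123}+d\Big(\sum u^i\wedge\alpha_i\Big).$$
This form is smooth, closed and invariant. At points of $L$ it equals $c\,u^{123}-\sum u^i\wedge\omega_i$, which is positive. Off $L$ it equals $\theta\wedge\omega+\sigma_0$, where
$$\begin{aligned}\sigma_0&=c\,u^{123}+F\wedge\lambda+d\eta\\
&=c\,u^{123}-V\sum u^i\wedge dy_j\wedge dy_k+\lambda\wedge d\mathcal A+V\sum du^i\wedge(y_j\,dy_k-y_k\,dy_j).\end{aligned}\tag{3}$$

### Step 2: the closed extension

Let $\psi(r)$ be a cut-off function equal to $1$ near $L$. Then $\omega_c=\omega+d(\psi\lambda)$ represents $[\omega_c]$. The 4-form
$$\Xi=F\wedge\omega_c+c\,d\psi\wedge u^{123}$$
is closed and compactly supported in $Y\setminus L$. For every closed 2-form $a$ on $Y\setminus L$, condition $(*)$ gives
$$\int a\wedge\Xi=2\pi\langle a,e\rangle-2\pi\sum_j c_j\,a(S_j)=0 .$$
By Poincaré duality, $\Xi=-d\sigma'$ with $\sigma'$ compactly supported in $Y\setminus L$. Put
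$$\chi=\theta\wedge\omega+\sigma,\qquad\sigma=\psi c\,u^{123}+F\wedge\psi\lambda+d(\psi\eta)+\sigma'.$$
Then $d\chi=\Xi+d\sigma'=0$. Near $L$ we have $\chi=\chi_0$, so $\chi$ is smooth on $M$.

### Step 3: positivity

The form $\varphi=\chi+K\pi^*\rho$ is closed and invariant, and $\iota_\xi\varphi=\pi^*\omega$. At points of $L$ the image of $d\pi$ is $TL$. So $\pi^*\rho$ vanishes there, and $\varphi$ is positive.

Elsewhere we need the pair $(\omega,\sigma+K\rho)$ to be positive. Outside any fixed neighbourhood of $L$ this holds for large $K$, by (P1). It therefore suffices to find $r_0$ and $K_0$ such that it holds whenever $0<r\le r_0$ and $K\ge K_0$.

Write $\omega=\sum u^i\wedge v^i$, where $v^i-dy_i$ is a combination of the $u^j$ with $O(r)$ coefficients. Put $\kappa=K|\mu|$. If $\mu<0$, replace each $v^i$ by $-v^i$; the resulting sign in $\omega$ is harmless by (P1). By (1) and (3),
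$$\sigma_0+K\rho\equiv[c,\kappa,V,\kappa]+E_1+E_2+E_3\pmod\omega .$$
Here $E_1=O(r)\,u^{123}$. The term $E_2$ is a bounded combination of monomials containing exactly one $v$. All coefficients of $E_3$ are $O(\kappa r)$. The implied constants do not depend on $K$.

At each point let $s$ be the positive solution of
$$c+\kappa s=(V+\kappa)s^2,$$
and let $m$ be the common value of the two sides. For small $r$ we have $V\geq c$, so $s\le1$. Also
$$m\ge c,\qquad m\ge\kappa s\ge\frac{\kappa^2}{V+\kappa}.$$

Pass to the coframe $(u^i,v^i/s)$ and divide the 3-form by $m$. With $B=\kappa s/m\in[0,1]$, the main term becomes
$$[\,1-B,\;B,\;1-Bs,\;Bs^2\,].\tag{4}$$
The three errors become, respectively,
$$O(r),\qquad O(s/m)=O(1/\kappa),\qquad O(\kappa r/m)=O\big(r(V+\kappa)/\kappa\big)=O(r+1/\kappa).$$

Moreover $(1-B)s=cs/m\le c/\kappa$. So as $K\to\infty$, the point $(B,s)$ approaches, uniformly, the compact set
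$$\mathcal K=\{(B,s)\in[0,1]^2: s=0\text{ or }B=1\}.$$
On the two segments of $\mathcal K$, the cubics associated with (4) are
$$u\big((1-B)u^2+3Buv-3v^2\big)\qquad\text{and}\qquad v\big(3u^2-3(1-s)uv-s^2v^2\big).$$
The quadratic factors have discriminants $9B^2+12(1-B)>0$ and $9(1-s)^2+12s^2>0$. Neither is divisible by the linear factor in front of it. By Lemma 3, the pair is positive at every point of $\mathcal K$. Openness and compactness now give $r_0$ and $K_0$. ∎

## 4. Two lemmas

**Lemma 4.** *In the setting of Theorem 2, suppose that:*

* *some $a\in H^2(Y)$ has $a^2=0$ and $\int_Ya\wedge\omega^2\neq0$;*
* *each map $\pi_1(L_j)\to\pi_1(Y)$ is trivial.*

*Then $M$ is not homotopy equivalent to a compact manifold with a torsion-free G₂-structure. Moreover, $\dim H^*(M)$ is at least the number of components of $L$.*

*Proof.* The last assertion follows from Borel's inequality $\dim H^*(M^{S^1})\le\dim H^*(M)$. Suppose now that $M\simeq M'$, where $\varphi'$ is a torsion-free structure on $M'$.

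If $\pi_1$ is finite, then $M'$ has holonomy G₂. Hence $\int b^2\wedge\varphi'<0$ for every non-zero $b\in H^2(M')$ [Jo, §10.2]. But $b=\pi^*a$ has $b^2=0$. It is non-zero because
$$\int_Mb\wedge\pi^*\omega\wedge\varphi=\pm2\pi\int_Ya\wedge\omega^2\ne0.$$
This is a contradiction.

If $\pi_1$ is infinite, a finite cover of $M'$ is $T^k\times Y'$. Here $k\ge1$, and $Y'$ is a simply connected Kähler manifold, possibly a point [Jo, §§3.5, 10.2]. The corresponding cover $\tilde M$ of $M$ therefore has a basis $\gamma_1,\dots,\gamma_k$ of $H^1$ and a class $w\in H^2$ with
$$\int\gamma_1\wedge\dots\wedge\gamma_k\wedge w^m\neq0,\qquad k+2m=7.$$

The circle action lifts to $\tilde M$, since its orbits are contractible. Represent these classes by invariant forms. By the second hypothesis, the $\gamma_i$ can be taken to vanish near the fixed set. The constants $\gamma_i(\xi)$ are then zero.

Write $\iota_\xi w=dh+\sum b_i\gamma_i$, with $h$ invariant and the $b_i$ constant. The form $\gamma_1\wedge\dots\wedge\gamma_k\wedge(w+h)^m$ is closed under $d-\iota_\xi$ and vanishes near the fixed set. By the localization formula its integral is zero, again a contradiction. ∎

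**Lemma 5.** *Let $Z$ be a compact 6-orbifold with a closed positive pair. Let $S$ be a compact 2-dimensional suborbifold that, in a chart at each of its points, is the fixed set of a central involution of the local group. Let $Z'\to Z$ replace the normal cones $\mathbb C^2/\pm1$ by their minimal resolutions. Then:*

* *$Z'$ has a closed positive pair, equal to the given one outside any prescribed neighbourhood of $S$;*
* *the underlying spaces of $Z'$ and $Z$ have the same fundamental group;*
* *$H^2(Z')$ is spanned by pull-backs from $Z$ and the classes of the exceptional divisors.*

*Proof.* All choices below are made invariantly in orbifold charts. Take $J$ and $\Omega$ from (P3). Then $S$ is a $J$-holomorphic curve. The $(-1)$-eigenbundle $\nu$ of the involution is a complex normal bundle, and $\Omega$ identifies $\Lambda^2\nu$ with $K_S$.

Choose a holomorphic structure on $\nu$ that makes this identification holomorphic. The total space of $\nu$ then has a holomorphic volume form $\Omega'$. Under a tubular neighbourhood identification, $\Omega'=\Omega$ at points of $S$. Let $r$ be a Hermitian norm on $\nu$.

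*Modifying $\rho$.* The closed form $\operatorname{Re}\Omega'-\rho$ vanishes along $S$. The radial homotopy writes it as $d\beta$ with $\beta=O(r^2)$. For a cut-off function $\psi$, the form $d(\psi(r/\epsilon)\beta)$ is $O(\epsilon)$. Adding it to $\rho$, we may assume that $\rho=\operatorname{Re}\Omega'$ near $S$. By (P3), positivity there just means that $\omega$ tames the complex structure of $\nu$.

*Modifying $\omega$.* Let $\omega_S$ be the pull-back to $\nu$ of $\omega|_S$. The form $\omega'=\omega_S+\sqrt{-1}\,\partial\bar\partial r^2$ is Kähler near $S$. The radial homotopy gives $\omega'-\omega=d\gamma$ with $\gamma=O(r)$. Choose a logarithmic cut-off $\psi$, equal to $1$ near $S$, with $|d\psi|\le\epsilon/r$. Then
$$\omega+d(\psi\gamma)=(1-\psi)\omega+\psi\omega'+O(\epsilon)$$
is taming for small $\epsilon$. So we may assume that $\omega=\omega'$ near $S$.

*Resolving.* The resolution of $\nu/\pm1$ is the line bundle $\mathcal O(-2)\to\mathbb P(\nu)$. The form $\Omega'$ extends to a holomorphic volume form on it. For $\omega$ we use the Calabi ansatz.

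Put $\tau=\log r^2$. The form $\Theta=\sqrt{-1}\,\partial\bar\partial\tau$ comes from $\mathbb P(\nu)$ and is positive on its fibres. So if $\tau_0$ is very negative, $\omega_S+a\Theta$ is positive on $\mathbb P(\nu)$ for $0<a\le e^{\tau_0}$. Fix $0<a<e^{\tau_0}$. Choose $g(\tau)$ with $g''>0$, with $g'=e^\tau$ for $\tau\ge\tau_0$, and with $g'=a+e^{2\tau}$ near $-\infty$. The closed form
$$\omega_S+g'\Theta+g''\sqrt{-1}\,\partial\tau\wedge\bar\partial\tau$$
is positive and equals $\omega'$ for $\tau\ge\tau_0$. Near the exceptional divisor it is $\omega_S+a\Theta+\frac{\sqrt{-1}}2\partial\bar\partial r^4$. This extends as a Kähler form, because $r^4$ is the squared norm on $\mathcal O(-2)$.

The fibres of $Z'\to Z$ are points and 2-spheres. The topological assertions follow from (T2) and the Leray spectral sequence. ∎

## 5. Simply connected examples from a K3 neck

This section proves Theorem 1 for the trivial group. It is independent of §§6–7.

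**The K3 surface.** Let $f$ be a smooth real plane sextic that is negative exactly on two disjoint discs in $\mathbb{RP}^2$. For example, perturb the product of the equations of two circles and a positive definite quadratic form. Let $X$ be the K3 surface $w^2=f$, with covering involution $\iota$.

The real locus $C$ of $X$ is connected, and $\chi(C)=-2$. Choose a holomorphic 2-form $\Omega_X$ defined over $\mathbb R$. Then $\iota^*\Omega_X=-\Omega_X$. On $C$, the form $\operatorname{Im}\Omega_X$ vanishes and $\operatorname{Re}\Omega_X$ is an area form.

By averaging, choose an $\iota$-invariant Kähler form $\kappa$ that changes sign under complex conjugation. Then $C$ is Lagrangian, so its Poincaré dual $\delta$ satisfies
$$\delta^2=-\chi(C)=2.$$

**The 6-manifold.** Let $z=s+\sqrt{-1}\,t$ be the coordinate on $T^2=\mathbb C/\mathbb Z[\sqrt{-1}]$. The closed positive pair
$$\omega=\kappa+ds\wedge dt,\qquad\rho=\operatorname{Im}(\Omega_X\wedge dz)$$
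descends to $(X\times T^2)/(\iota,-1)$. This space is the quotient of $X\times\mathbb C$ by a group generated by involutions with fixed points. It is therefore simply connected, by (T1).

Let $Y$ be the resolution given by Lemma 5; it is a Borcea–Voisin threefold. The singularities lie over $t\in\{0,\frac12\}$. So we may leave the neck $X\times S^1\times[\frac18,\frac38]$ unchanged.

**The walls.** Fix $n\ge1$. Choose levels $t_1<\dots<t_{4n}$ inside the neck, with constant spacing $\ell$, and put
$$L_j=C\times S^1\times\{t_j\}.$$
Both $\omega$ and $\rho$ pull back to zero on $L_j$. Let $e$ be dual to the chain
$$\sum_{p=0}^{n-1}C\times S^1\times\big([t_{4p+1},t_{4p+2}]-[t_{4p+3},t_{4p+4}]\big).$$
On successive intervals, $e$ restricts to $X$ as $0,\delta,0,-\delta,0,\dots$. It jumps at $t_j$ by $\epsilon_j\delta$, where the signs $\epsilon_j$ repeat the pattern $+,-,-,+$.

**Condition $(*)$.** Given $a\in H^2(Y\setminus L)$, let $a_0,\dots,a_{4n}$ be its values on $C\times\mathrm{pt}$ in the successive intervals. The class $a-a(S_j)e$ extends across $L_j$. Since $\delta^2=2$, this gives
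$$a_j-a_{j-1}=2\epsilon_j\,a(S_j).$$
The cycle $C\times S^1$ is non-zero in $H_3(Y)$, because $\operatorname{Re}(\Omega_X\wedge dz)$ has positive integral over it. By (T3), $\sum\epsilon_ja(S_j)=0$, so $a_{4n}=a_0$. Therefore
$$\sum_ja(S_j)=\frac12\sum_j\epsilon_j(a_j-a_{j-1})=\sum_p(a_{4p+1}-a_{4p+3})=\frac1\ell\langle a,e\rangle .$$
This is $(*)$ with $c_j=\ell$. Theorem 2 gives a simply connected closed G₂-manifold $M_n$.

Let $a$ be the pull-back of a 2-form of integral $1$ supported in the interior of $S^1\times[\frac18,\frac38]$. Then $a^2=0$ and $\int a\wedge\omega^2=\int_X\kappa^2>0$. By Lemma 4, $M_n$ is not homotopy equivalent to a torsion-free G₂-manifold, and $\dim H^*(M_n)\ge4n$. ∎

*Remark.* Tolman's mechanism is visible here if we regard $t$ as a moment map. Up to scale, the reduced class in $H^2(X)$ follows the path $b(t)=b_0+g(t)\delta$. The class $b_0$ is a multiple of $[\operatorname{Im}\Omega_X]$, and $g$ is piecewise linear with $b'=-e$, moving between $\ell/2$ and $-\ell/2$. The Duistermaat–Heckman function $b_0^2+2g(t)^2$ has a concave corner at each wall and is strictly convex where $e\ne0$. The path closes up inside a positive definite 2-plane, which requires $b^+>1$.

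## 6. Hyperbolic orbifolds with prescribed surfaces

We write $|N|$ for the underlying space of an orbifold $N$.

**Proposition 6.** *Let $G$ be a finitely presented group and let $n\ge1$. There is a compact oriented hyperbolic 4-orbifold $N$ with $\pi_1|N|\cong G$, whose local groups are diagonal subgroups of $SO(4)$. Its smooth locus contains compact oriented embedded totally geodesic surfaces*
$$\Sigma_1=\Sigma_1^+\sqcup\Sigma_1^-,\qquad\Sigma_2=\Sigma_2^+\sqcup\Sigma_2^-,$$
*with trivial normal bundles and the following properties.*

* **(a)** *$\Sigma_1$ and $\Sigma_2$ meet in finitely many points, where their tangent planes are orthogonal complements. Every component of either surface contains such a point. Also $\Sigma_1^\pm\cap\Sigma_2^\mp=\emptyset$.*
* **(b)** *$\Sigma_i^+$ and $\Sigma_i^-$ have the same area and the same class in $H_2(|N|;\mathbb R)$.*
* **(c)** *Some closed 2-form $\zeta$ on $N$ restricts to the area form on $\Sigma_1$ and to zero on $\Sigma_2$.*
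* **(d)** *$\Sigma_1$ has at least $n$ components. Every loop in $\Sigma_1$ or in $\Sigma_2$ is null-homotopic in $|N|$.*

### Step 1: a three-dimensional group

Let $\Gamma_{12}$ be the reflection group of the right-angled hyperbolic dodecahedron. Panov and Petrunin [PP] proved that every finitely presented group is $\pi_1(\mathbb H^3/\Gamma')$ for some finite-index subgroup $\Gamma'\subset\Gamma_{12}$. By (T1), this fundamental group is $\Gamma'/\langle\operatorname{Tor}\Gamma'\rangle$, where $\operatorname{Tor}$ denotes the set of elements of finite order.

Apply their theorem to $G\times(\mathbb Z/3)^m$ with $m\ge2$. Some torsion element of $\Gamma'$ reverses orientation. Otherwise $\mathbb H^3/\Gamma'$ would be a closed 3-manifold, and the fundamental group of a closed 3-manifold cannot contain $(\mathbb Z/3)^2$ [Ep].

Let $\Gamma_0\subset\Gamma'$ be the preimage of $G$. It contains all the torsion of $\Gamma'$. Thus $\Gamma_0/\langle\operatorname{Tor}\Gamma_0\rangle=G$, the index of $\Gamma_0$ in $\Gamma_{12}$ is at least $3^m$, and $\Gamma_0$ has an orientation-reversing torsion element.

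### Step 2: some facets of the 120-cell

Tile $\mathbb H^4$ by right-angled 120-cells, and let $P_0$ be one tile. The hyperplanes of the tiling are called *walls*. Two distinct walls are orthogonal or ultraparallel. The nerve of the facets of $P_0$ is the boundary of the 600-cell, a flag complex with no induced 4-cycle.

Let $f_1,\dots,f_4$ be the facets at a vertex. The pentagons $\Pi_1=f_1\cap f_2$ and $\Pi_2=f_3\cap f_4$ meet orthogonally at that vertex. Let $E$ be the set of the ten facets that meet $\Pi_1\cup\Pi_2$.

The nerve of $E$ contains the stars of the edges $f_1f_2$ and $f_3f_4$, which meet in a tetrahedron. It has no further edges. Indeed, suppose an edge joined vertices $p$ and $q$ of the two stars, both outside the tetrahedron. Choose $i\in\{1,2\}$ with $f_i$ not adjacent to $q$, and $j\in\{3,4\}$ with $f_j$ not adjacent to $p$. Then $p,f_i,f_j,q$ is an induced 4-cycle, which is impossible. So the nerve of $E$ is contractible.

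Let $D$ be the facet opposite $f_1$, and let $U$ be the set of its twelve neighbours. The reflections in $U$ generate a copy of $\Gamma_{12}$. Opposite facets are at graph distance $5$, so no member of $E$ meets a member of $U\cup\{D\}$. The nerve of
$$T=E\cup U\cup\{D\}$$
therefore has two components, both contractible.

### Step 3: a larger, coloured polytope

**Lemma 7.** *There is a compact right-angled polytope $P\supset P_0$ with a facet in the wall of each $t\in T$, again denoted $t$. Its facets can be coloured by $T\cup\{0\}$ so that, with $K_c$ the union of the facets of colour $c$:*

1. *each $t\in T$ has colour $t$, and each $K_c$ is connected;*
2. *$K_c$ is a single facet for $c\in U\cup\{D\}$, and the neighbours of $D$ are the members of $U$;*
3. *$K_c$ meets $K_{c'}$ whenever $c\in E\cup\{0\}$ and $c'\in E\cup U$;*
4. *$K_{f_1}\cap K_{f_2}=\Pi_1$ and $K_{f_3}\cap K_{f_4}=\Pi_2$, and the facets meeting $\Pi_1\cup\Pi_2$ are those in $E$.*

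*Proof.* Let $o$ be the centre of $P_0$. Each wall $t$ subtends a closed convex cap $B_t$ in the visual sphere $S^3$ at $o$. The caps of the members of $T$ have the same nerve as $T$. By the nerve theorem and Alexander duality, the complement of their union is connected.

Let $t\in E\cup U$. The other caps of $T$ cut $\partial B_t\cong S^2$ in discs whose nerve is a proper subcomplex of the icosahedron. So they do not cover $\partial B_t$.

Consider the unordered pairs $\{s,t\}$ of distinct non-adjacent facets with $s\in E$ and $t\in E\cup U$. By the above, for each such pair we can choose an arc from $\operatorname{int}B_s$ to $\operatorname{int}B_t$ that misses the other caps of $T$. By general position we may take the arcs to be disjoint.

Let $P$ be the intersection of the half-spaces containing $o$ that are bounded either by a wall of $T$ or by a wall at distance at least $R$ from $o$. It contains no ray, so it is a compact right-angled polytope. The faces $D$, $\Pi_1$ and $\Pi_2$ are cut out by walls of $T$. They are therefore faces of $P$, with the same neighbouring facets as in $P_0$.

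As $R\to\infty$, the visual diameters of the facets outside $T$ tend to zero uniformly. Take $R$ large and project the arcs radially to $\partial P$. The arc for $\{s,t\}$ then runs from the facet $s$ to the facet $t$. Among the facets it meets, choose a shortest chain of adjacent facets from $s$ to $t$. For large $R$, the interior facets of this chain meet no member of $T\setminus\{s,t\}$ and no interior facet of another chain. Give them the colour $s$. Give each $t\in T$ the colour $t$, and give all remaining facets the colour $0$.

The nerve of all the facets of $P$ is a simplicial 3-sphere. The facets of non-zero colour span a full subcomplex $\mathcal X$, which is the nerve of $T$ with arcs attached. Hence $H^2(\mathcal X)=0$, and $K_0$ is connected by Alexander duality.

For $t\in E\cup U$, the link of $t$ in $\mathcal X$ is a proper subcomplex of the icosahedron together with isolated points. This is not a 2-sphere, so $t$ meets $K_0$.

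No chain joins $f_1$ to $f_2$, or $f_3$ to $f_4$, which gives (4). The remaining assertions hold by construction. ∎

### Step 4: the orbifold

Let $W$ be the reflection group of $P$. Let $Q$ be the quotient in which adjacent generators of the same colour are identified. The kernel of $W\to Q$ is generated by orientation-preserving involutions. By Lemma 7,
$$Q=\Gamma_{12}\times\big(\langle D\rangle*A\big),\qquad A=(\mathbb Z/2)^{E\cup\{0\}}.$$

Let $\mathcal R$ be the kernel of $\langle D\rangle*A\to A$. It is generated by the conjugates $D^g$ of $D$. Let $H$ consist of the elements of even length in $\Gamma_0\times\mathcal R$. Let $\Gamma\subset W$ be the preimage of $H$, and put $N=\mathbb H^4/\Gamma$. This is a compact oriented orbifold with diagonal local groups.

The projection $\Gamma\to\Gamma_0$ is onto. Every torsion element $\tau\in\Gamma_0$ is conjugate in $\Gamma_{12}$ to a product $\tau_0$ of commuting generators from $U$. Both $\tau_0$ and $\tau_0D$ have finite order in $W$. So for even $\tau$ the element $(\tau,1)$ lifts to a torsion element of $\Gamma$, and for odd $\tau$ every $(\tau,D^g)$ does.

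By Step 1 an odd $\tau$ exists. The products
$$(\tau,D^g)(\tau,D^h)=(1,D^gD^h)$$
generate the kernel of $H\to\Gamma_0$. Thus the kernel of $\Gamma\to\Gamma_0$ lies in $\langle\operatorname{Tor}\Gamma\rangle$, and $\operatorname{Tor}\Gamma$ maps onto $\operatorname{Tor}\Gamma_0$. By (T1),
$$\pi_1|N|=\Gamma/\langle\operatorname{Tor}\Gamma\rangle=\Gamma_0/\langle\operatorname{Tor}\Gamma_0\rangle=G.$$

### Step 5: the surfaces

The space $|N|$ is glued from copies of $P$, which we call *cells*, indexed by $H\backslash Q$. Crossing a facet multiplies the index on the right by the colour of that facet. Since $H$ lies in the kernel of $Q\to A$, the group $A$ acts freely on the set of cells.

Let $\Sigma_i$ be the preimage of $\Pi_i$ under $|N|\to P$. The stabilizers in $W$ of points of $\Pi_1\cup\Pi_2$ inject into $A$. So the $\Sigma_i$ are embedded totally geodesic surfaces in the smooth locus. They meet orthogonally over the vertex $\Pi_1\cap\Pi_2$, and every component contains a point over that vertex.

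*Property (d).* Seven facets meet $\Pi_1$, so a component of $\Sigma_1$ meets at most $2^7$ cells. There are at least $3^m$ cells, and each meets $\Sigma_1$. Taking $m$ large gives at least $n$ components. A loop in $\Sigma_i$ is represented by a conjugate of a word in $E$. Such an element maps trivially to $\Gamma_0$, and hence to $G$.

*Properties (a) and (b).* For $c\in E\cup\{0\}$, let $\chi_c:Q\to\{\pm1\}$ be the character that is $-1$ on the generator $c$ only. Define a continuous function on $|N|$ by
$$d_c(q,p)=\chi_c(q)\operatorname{dist}(p,K_c),\qquad q\in H\backslash Q,\ p\in P.$$
By Lemma 7(4),
$$\Sigma_1=\{d_{f_1}=d_{f_2}=0\},\qquad\Sigma_2=\{d_{f_3}=d_{f_4}=0\}.$$
Near each surface, its two defining functions are signed distances to orthogonal hypersurfaces. So $\Sigma_i$ is the regular zero set of a map to $\mathbb R^2$. It therefore has trivial normal bundle and is null-homologous with the induced orientation.

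The function $d_0$ does not vanish on $\Sigma_1\cup\Sigma_2$. Let $\Sigma_i^\pm$ be the part of $\Sigma_i$ where $\pm d_0>0$, and reverse the orientation of $\Sigma_i^-$. Then $[\Sigma_i^+]=[\Sigma_i^-]$. Multiplication by the generator $0$ matches the pentagons of $\Sigma_i^+$ with those of $\Sigma_i^-$, so the areas agree. This proves (a) and (b).

*Property (c).* By Lemma 7 we can map a triangle into $P$ with its three sides in $f_1$, $f_2$ and $K_0$. We arrange that one corner is a quarter of a normal disc at an interior point of $\Pi_1$, and that the triangle otherwise avoids $\Pi_1\cup\Pi_2$.

For each orbit of $\langle f_1,f_2,0\rangle\cong(\mathbb Z/2)^3$ on the cells, the eight copies of the triangle form a map $S^2\to|N|$. This sphere misses $\Sigma_2$. It meets each of $\Sigma_1^+$ and $\Sigma_1^-$ once, transversally. Orient it to meet $\Sigma_1^+$ positively. By (b), it then meets $\Sigma_1^-$ positively too.

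Every pentagon of $\Sigma_1$ is met by exactly one of these spheres. Let $\zeta$ represent the Poincaré dual of their sum, multiplied by $\operatorname{area}(\Pi_1)$. Then $\zeta$ has the required integral on every component of $\Sigma_1$ and $\Sigma_2$. On $\Sigma_i$ it therefore differs from the required form by an exact form $d\mu_i$.

Extend $\mu_i$ to $N$ using the normal projection and a cut-off function. By orthogonality, the extension pulls back to zero on the other surface. Subtracting $d\mu_1+d\mu_2$ from $\zeta$ proves (c). ∎

## 7. Proof of Theorem 1

Take $N$ from Proposition 6. Let $Z\to N$ be its twistor space, the unit sphere bundle of $\Lambda^+$. The norm is chosen so that the standard triples of oriented orthonormal coframes are orthonormal.

### The positive pair

Write a point of $Z$ locally as $\sum x_i\omega_i$, and let $\nabla x_i$ be the covariant differentials for the Levi-Civita connection. Put
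$$\beta=\sum x_i\omega_i,\qquad\upsilon=\sum x_i\,\nabla x_j\wedge\nabla x_k,\qquad\omega_0=\beta-\upsilon,\qquad\rho=d\beta=\sum\nabla x_i\wedge\omega_i .$$
The form $\omega_0$ is Reznikov's symplectic form [Re, FP]. We check directly that $(\omega_0,\rho)$ is a closed positive pair.

On $\mathbb H^4$ use the coframe $w^0=dt$, $w^i=e^t\,dy_i$. Then
$$\nabla x_i=dx_i+x_kw^j-x_jw^k,$$
and the curvature components are $dw^i+w^j\wedge w^k=\omega_i$. Hence $d\upsilon=\sum\nabla x_i\wedge\omega_i=d\beta$, so $\omega_0$ is closed. At $x=(1,0,0)$, with $\theta$ an additional covector,
$$\theta\wedge\omega_0+\rho=-\theta\wedge\nabla x_2\wedge\nabla x_3+\theta\wedge\omega_1+\nabla x_2\wedge\omega_2+\nabla x_3\wedge\omega_3 .$$
This has the form $-\varphi_0$, so it is positive. By homogeneity the pair is positive everywhere. The orientation of $Z$ is that of $N$ together with the fibre orientation $-\upsilon$.

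Fix $0<\epsilon<1$ so small that $(\omega,\rho)$ is still positive, where
$$\omega=\omega_0-\epsilon\zeta.$$

### The resolution

The element $-1\in SO(4)$ fixes the whole twistor fibre over its fixed point. Any other non-trivial diagonal element fixes two antipodal points of that fibre. Two distinct such elements fix the same points only if their product is $-1$.

First apply Lemma 5 to the fibres over the points of $N$ whose local group contains $-1$. Afterwards all local groups have order at most $2$. By (P2), the remaining involutions act as $\operatorname{diag}(1,-1,-1)$ on $\mathbb C^3$. A second application of Lemma 5 gives a smooth manifold $Y$ with a closed positive pair.

By (T2), $\pi_1(Y)=\pi_1|N|=G$. We leave the pair unchanged over a neighbourhood of $\Sigma_1\cup\Sigma_2$.

### The fixed locus

Let $\Sigma$ be a component of $\Sigma_1$ or of $\Sigma_2$. Put $h_\Sigma=\epsilon$ in the first case and $h_\Sigma=0$ in the second. Put $s_\Sigma=\pm1$ according as $\Sigma\subset\Sigma_i^\pm$.

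The oriented tangent planes of $\Sigma$ define a section $p$ of $Z|_\Sigma$. It is parallel because $\Sigma$ is totally geodesic. Let $h=x\cdot p$ be the height function on $Z|_\Sigma$, and let $dA$ be the area form of $\Sigma$. On $Z|_\Sigma$ we have
$$\omega=(h-h_\Sigma)\,dA-\upsilon,\qquad\rho=dh\wedge dA.\tag{5}$$
Define a circle bundle and a disc bundle over $\Sigma$ by
$$L_\Sigma=\{h=h_\Sigma\},\qquad C_\Sigma=\{h\ge h_\Sigma\}.$$
On $L_\Sigma$, the vector $\nabla x$ is orthogonal to both $x$ and $p$, so $\upsilon$ pulls back to zero. By (5), so do $\omega$ and $\rho$.

At a point of $\Sigma_1\cap\Sigma_2$, the two sections $p$ agree if the intersection is positive and are antipodal if it is negative. In both cases the circle for $\Sigma_2$ is the equator and the circle for $\Sigma_1$ is a different, parallel circle. So the $L_\Sigma$ are pairwise disjoint. Let $L$ be their union.

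Orient $C_\Sigma$ by $dA\wedge(-\upsilon)$, and let $\gamma_\Sigma\in H^2(Y\setminus L;\mathbb Z)$ be its dual class. Put
$$e=\sum_\Sigma s_\Sigma\gamma_\Sigma .$$
Orient the linking spheres $S_\Sigma$ so that $e(S_\Sigma)=1$. Then $s_\Sigma\gamma_\Sigma$ takes the value $1$ on $S_\Sigma$ and $0$ on the other linking spheres. By (T3), condition $(*)$ follows from the next two claims.

**Claim 1.** *$\langle a,e\rangle=0$ for every $a\in H^2(Y)$.*

Here $\langle a,e\rangle=\sum s_\Sigma\int_{C_\Sigma}a\wedge\omega$. By Lemma 5 and the Leray–Hirsch theorem, $H^2(Y)$ is spanned by exceptional classes, pull-backs of classes $b\in H^2(N)$, and the pull-back of $[\omega_0]$. The exceptional classes can be represented by forms that vanish near every $C_\Sigma$. For the others, (5) gives
$$\int_{C_\Sigma}b\wedge\omega=2\pi(1-h_\Sigma)\,b(\Sigma),\qquad\int_{C_\Sigma}\omega_0\wedge\omega=2\pi\operatorname{area}(\Sigma)\int_{h_\Sigma}^1(2h-h_\Sigma)\,dh .$$
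By Proposition 6(b), the contributions of $\Sigma_i^+$ and $\Sigma_i^-$ cancel in both cases.

**Claim 2.** *$c_\Sigma:=\langle s_\Sigma\gamma_\Sigma,e\rangle$ is positive for every $\Sigma$.*

The normal bundle of $C_\Sigma$ is pulled back from that of $\Sigma$, so it is trivial. Hence $\langle\gamma_\Sigma,\gamma_\Sigma\rangle=0$.

For $\Sigma'\neq\Sigma$, the manifolds $C_\Sigma$ and $C_{\Sigma'}$ meet transversally in $Y\setminus L$, inside the fibres over $\Sigma\cap\Sigma'$. Over a negative intersection point the two caps are disjoint. Over a positive one they meet in the cap $\{h\ge\epsilon\}$, which is positively oriented and has $\omega$-area $2\pi(1-\epsilon)$. By Proposition 6(a), $s_\Sigma=s_{\Sigma'}$ whenever the surfaces meet. Thus
$$c_\Sigma=2\pi(1-\epsilon)\cdot\#\{\text{positive points of }\Sigma_1\cap\Sigma_2\text{ lying on }\Sigma\}.$$

Suppose, for instance, that $\Sigma\subset\Sigma_1^+$. By (a) and (b), $\Sigma\cdot\Sigma_2^+=\Sigma\cdot\Sigma_2^-=0$. Yet $\Sigma$ meets $\Sigma_2^+$, so at least one intersection point is positive. The other three cases are the same. This proves Claim 2.

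### Conclusion

Theorem 2 gives a compact 7-manifold $M$ with $\pi_1(M)=G$ and a circle-invariant closed G₂-structure.

It remains to check the hypotheses of Lemma 4. By Proposition 6(d), each map $\pi_1(L_\Sigma)\to\pi_1(Y)$ is trivial. Let $a\in H^2(Y)$ be the pull-back of the Thom class of one component $\Sigma$ of $\Sigma_1$. Its normal bundle is trivial, so $a^2=0$. By (5),
$$\int_Ya\wedge\omega^2=\int_{Z|_\Sigma}2(h-\epsilon)\,dA\wedge(-\upsilon)=-8\pi\epsilon\operatorname{area}(\Sigma)\ne0.$$

By Lemma 4, $M$ is not homotopy equivalent to a compact torsion-free G₂-manifold, and $\dim H^*(M)\ge n$. Since $n$ is arbitrary, infinitely many homotopy types occur. ∎
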